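\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rmk*}{Remark}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\Vp}{V_{\mathrm{per}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[The Minami estimate in the continuum]{A convexity inequality, and the Minami estimate for continuum random Schr\"odinger operators}
\author{Claude}
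\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an averaging inequality for self-adjoint operators that depend linearly on independent random variables. It controls the determinant formed by the first-order energy shifts of $m$ approximate null vectors, with no restriction on the rank or sign of the perturbations.

From it we deduce the Minami estimate for the continuum Anderson model in every dimension. Near the bottom of the spectrum, the $m$-th factorial moment of the number of eigenvalues in an interval $I$, for a box $\Lambda$, is at most $C_m(|I||\Lambda|)^m$ for every $m$. The proof uses neither localization nor a covering condition. Under a covering condition, the same bound holds at all energies once the number of eigenvalues exceeds a constant. For a class of Gaussian potentials the full estimate holds at all energies, up to a power of $\ln|\Lambda|$.
\end{abstract}
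\maketitle

\section{Introduction}

\subsection{Small eigenvalues and convexity}
Let $A_0$ be a self-adjoint operator on a real Hilbert space, bounded below and with compact resolvent, and let $B_j$, $j\in\cJ$, be finitely many bounded symmetric operators. Put
\[A_\omega=A_0+\sum_{j\in\cJ}\omega_jB_j,\]
where the $\omega_j$ are independent, take values in $(0,\omega_+)$, and have densities bounded by a number $\rho$. How likely is it that $A_\omega$ has $m$ eigenvalues in $(-\epsilon,\epsilon)$?

If $f$ is the normalized eigenvector of a simple eigenvalue, the numbers $\ip f{B_jf}$ are the partial derivatives of that eigenvalue. One therefore expects a probability of order $\epsilon^m$ when these gradients are linearly independent. A direct change of variables meets two obstacles. Eigenvalues are not smooth where they meet, and for $B_j$ of infinite rank there is no evident bound on the number of preimages. The gradient of a smooth, strictly convex function has neither defect. Our first result comes from a convex function whose Hessian dominates the quantities we need.

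\begin{thm}\label{thm:abstract}
Let $Y\ge0$ have finite rank. Suppose there are constants $\kappa$ and $L_j$ such that, for all $\omega\in(0,\omega_+)^{\cJ}$,
\begin{enumerate}[I.]
\item $A_\omega+\kappa Y\ge1$;
\item $\left|\tr\left(B_j\one_{(-\infty,0)}(A_\omega-\lambda Y)\right)\right|\le L_j$ for all $\lambda\in\R$ and $j\in\cJ$.
\end{enumerate}
Then for every $J\subset\cJ$ with $|J|=m$ there is a random variable $\Delta_J\ge0$ with
\be\label{eq:Delta}\E\Delta_J\le(2\pi m\rho)^m\prod_{j\in J}L_j\ee
and the following property. Almost surely, all vectors $f_a,g_a$ that satisfy $A_\omega f_a=Yg_a$, $a=1,\dots,m$, obey
\be\label{eq:abstract}
\Big(\det\big[\ip{f_a}{B_jf_a}\big]_{a\le m,\,j\in J}\Big)^2\le\Delta_J\prod_{a=1}^m\|f_a\|^2\big(\ip{f_a}{Yf_a}+\ip{g_a}{Yg_a}\big).
\ee
\end{thm}

\begin{rmk*}
The operator $Y$ sets the width of the energy window. In finite dimension one may take $Y=\epsilon$. A unit vector in the spectral subspace of $[-\epsilon,\epsilon]$ then contributes a factor of at most $2\epsilon$ to \eqref{eq:abstract}. The $f_a$ need not be eigenvectors, and they need not be orthogonal.
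\end{rmk*}

\subsection{Application to random Schr\"odinger operators}
The continuum Anderson model describes an electron in a crystal with impurities of random strength. Its Hamiltonian is
\be\label{eq:H}H_\omega=-\Delta+\Vp+V_1+\sum_j\omega_ju_j,\qquad u_j(x)=u(x-j),\quad j\in\Z^d,\ee
where $\Vp$ is periodic and $V_1\ge0$ is an optional deterministic background. We restrict $H_\omega$ to a box $\Lambda$. We write $P(I)$ for the spectral projection of the restriction onto an interval $I$, and $N(I)=\tr P(I)$. The estimate we are after is
\be\label{eq:minami}
\E\big[N(I)(N(I)-1)\cdots(N(I)-m+1)\big]\le C\,(\rho\,|I|\,|\Lambda|)^m .
\ee
The case $m=1$ is Wegner's estimate and the case $m=2$ is Minami's. The powers of $|I|$ and $|\Lambda|$ are those of a Poisson process.

\subsubsection{Previous results}
For the lattice Anderson model, Minami \cite{Min} proved \eqref{eq:minami} with $m=2$ and deduced Poisson statistics in the localized regime. General $m$ was treated in \cite{BHS,GV,CGK}. These proofs use the fact that each random variable multiplies an operator of rank one.

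Less is known beyond rank one. Tautenhahn and Veseli\'c \cite{TV} handled lattice alloys that can be transformed to the uncorrelated case. For perturbations of finite rank $k$, Hislop and Krishna \cite{HK} bounded the probability of more than $k$ eigenvalues. Elgart and Schmidt \cite{ES}, whose paper is our starting point, reduced the counting problem to Schur complements of bounded size. They obtained $m$-level estimates for block potentials with enough randomness in each block. They also pointed out that a Minami estimate for correlated potentials has to use the kinetic energy.

In the continuum each $u_j$ has infinite rank. Wegner's estimate is known in optimal form \cite{CHK}. Combes, Germinet and Klein \cite{CGK2} announced the case $m=2$ near the bottom of the spectrum, but their argument has a gap, as recorded in \cite{ES}. Klein, Lenoble and M\"uller \cite{KLM} name this estimate as the one missing step in extending their bound on the ac-conductivity to the continuum. In dimension one, Klopp \cite{K} proved a weaker estimate in the localized regime.

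In higher dimensions the best result we know is due to Dietlein and Elgart \cite{DE}. Near the bottom of the spectrum they prove
\[\pr(N(I)\ge2)\le C_p\,|\Lambda|^4\,|I|\,\big|\ln|I|\big|^{-p}\qquad\text{for every }p,\]
assuming a covering condition and a Lipschitz density that is bounded below. This suffices for Poisson statistics, although its gain over Wegner's estimate is only logarithmic.

Our argument borrows two ideas from \cite{DE}. One is that at low energy the kinetic term prevents different eigenfunctions from responding identically to all the $u_j$. The other is to conjugate $H_\omega-E$ by a weight. Determinants of eigenfunction profiles were used as Jacobians, for rank one perturbations, by Aizenman and Warzel \cite{AW}.

\subsubsection{The $m$-level estimate for the continuum Anderson model}
Let $\Lambda$ be any rectangular box with vertices in $\Z^d$, with Dirichlet or periodic boundary conditions. In the Dirichlet case $\cJ$ is the set of $j$ for which $u_j$ is nonzero on $\Lambda$. In the periodic case $\cJ$ is the set of lattice points of the torus, $u_j$ is periodized, and distances are measured on the torus.

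\medskip\noindent{\bf (A)} {\it The function $u\ge0$ is bounded, compactly supported and nonzero. The potential $\Vp$ is bounded and $\Z^d$-periodic, normalized by $\inf\sigma(-\Delta+\Vp)=0$. The potential $V_1\ge0$ is bounded. The $\omega_j$ are independent, take values in $(0,\omega_+)$, and have densities bounded by $\rho$.}

\medskip\noindent Some statements also use the covering condition:

\medskip\noindent{\bf (B)} {\it $\sum_{j\in\Z^d}u(x-j)$ is bounded below by a positive constant.}
\medskip

\begin{thm}\label{thm:main}
Assume {\bf (A)}.
\begin{enumerate}[I.]
\item There is $E_0>0$, depending only on $d$, $u$ and $\Vp$, such that \eqref{eq:minami} holds for every $m\ge1$ and every interval $I\subset(-\infty,E_0]$.
\item Assume also {\bf (B)}. For all $E_1>0$ and $m\ge1$ there is $N_0$ such that, for every interval $I\subset(-\infty,E_1]$,
\[\E\big[N(I)^m\,\one_{\{N(I)\ge N_0\}}\big]\le C\,(\rho\,|I|\,|\Lambda|)^m.\]
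\item Assume also {\bf (B)}, $d=1$ and Dirichlet boundary conditions. Then for all $E_1>0$ and $m\ge1$, \eqref{eq:minami} holds for every interval $I\subset(-\infty,E_1]$.
\end{enumerate}
The constants $C$ and $N_0$ depend only on $m$, $d$, $u$, $\Vp$, $E_1$ and upper bounds for $\omega_+$ and $\|V_1\|_\infty$.
\end{thm}

Behind this theorem is a local estimate with no volume factor. It is the counterpart of Minami's bound on the determinant of the imaginary part of the Green function. For a finite set $S\subset\Z^d$, let $\chi_S$ be the indicator function of $S+[0,1)^d$. For an operator $T\ge0$ of finite rank, let $\mu_1(T)\ge\mu_2(T)\ge\dots$ be its eigenvalues.

\begin{thm}\label{thm:local}
In each of the three cases of Theorem \ref{thm:main} there is an integer $k$, equal to $1$ in cases I and III, such that for all $m$ and $S$
\[\E\prod_{a=1}^m\mu_{k(a-1)+1}\big(P(I)\chi_SP(I)\big)\le C\,(\rho\,|I|)^m.\]
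Here $k$ does not depend on $m$, $S$, $I$ or $\Lambda$. The constant $C$ depends on $|S|$ and on the parameters listed in Theorem \ref{thm:main}.
\end{thm}

\subsubsection{Examples}\mbox{}

$\bullet$ Level spacing. Cover $[0,E_0]$ by overlapping intervals of length $2\epsilon$. Theorem \ref{thm:main} shows that two eigenvalues below $E_0$ lie within $\epsilon$ of each other with probability at most $C\rho^2|\Lambda|^2\epsilon$. The corresponding bound in \cite{DE}, which uses localization, is $C|\Lambda|^2\exp(-|\ln\epsilon|^{1/(9d)})$.

$\bullet$ Wires. Let $d\ge3$, $\Vp=V_1=0$ and $u=\one_{[0,1]^d}$, and impose Dirichlet conditions on $(0,L)\times(0,1)^{d-1}$. The variables separate, and the second transverse eigenvalue is degenerate. So for every $\omega$ there is a multiple eigenvalue in a fixed bounded interval, and some $I$ of length $\epsilon$ has $\pr(N(I)\ge2)\ge c\epsilon$. A statement valid for all boxes therefore needs the energy restriction in case I and the threshold $N_0$ in case II. We do not settle whether \eqref{eq:minami} holds at high energies on large cubes when $d\ge2$.

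$\bullet$ Gaussian potentials. The energy restriction compares the wavelength with the size of an impurity. It disappears when the potential is random on all small scales.

\begin{thm}\label{thm:gauss}
Let $V$ be a centered stationary Gaussian field on $\R^d$ with continuous sample paths. Suppose its spectral measure dominates $c(1+|\xi|)^{-2s}d\xi$ for some $c>0$ and some positive integer $s$. Then for all $E_1>0$ and $m\ge1$ there is $C$ such that the Dirichlet restriction of $-\Delta+V$ satisfies
\[\E\big[N(I)(N(I)-1)\cdots(N(I)-m+1)\big]\le C\,(|I|\,|\Lambda|)^m\ln^{C}(2+|\Lambda|)\]
for all boxes $\Lambda$ and all intervals $I\subset(-\infty,E_1]$.
\end{thm}
This applies, for instance, to the covariance $e^{-|x|}$.

\subsection{Organization of the paper}
Section \ref{sec:abstract} contains the proof of Theorem \ref{thm:abstract}. Theorems \ref{thm:main} and \ref{thm:local} are derived from it in Section \ref{sec:main}, and Theorem \ref{thm:gauss} in Section \ref{sec:gauss}. Two deterministic lemmas on the Schr\"odinger equation are left for Section \ref{sec:proofs}.

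\section{Proof of Theorem \ref{thm:abstract}}\label{sec:abstract}

\subsection{Notation}
We write $\im T=(T-T^*)/2i$, and $\|\cdot\|_2$ denotes the Hilbert--Schmidt norm. For self-adjoint $A$, let $\tr A_-$ be the sum of the absolute values of the negative eigenvalues. It is the maximum of $-\tr(AQ)$ over finite rank projections $Q$, attained at $Q=\one_{(-\infty,0)}(A)$. Hence it is convex in $A$, with subgradient $-\one_{(-\infty,0)}(A)$. Finally, $d\mathfrak c(\lambda)=d\lambda/(\pi(1+\lambda^2))$ is the Cauchy distribution.

\subsection{A lower bound on a Hessian}

\begin{prop}\label{prop:hess}
Let $Y$ be a real positive definite matrix. The function
\[\Phi(A)=\int_\R\big[\tr(A-\lambda Y)_--\tr(-\lambda Y)_-\big]\,d\mathfrak c(\lambda)\]
of the real symmetric matrix $A$ is smooth and convex. For every real symmetric $B$ and every real vector $f$,
\be\label{eq:hess}
\ip f{Bf}^2\le\pi\,\partial_B^2\Phi(A)\,\|f\|^2\big(\ip f{Yf}+\ip{Af}{Y^{-1}Af}\big).
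\ee
\end{prop}

\begin{proof}
The integrand is convex and Lipschitz in $A$, uniformly in $\lambda$. The matrix $A-\lambda Y$ is invertible for all but finitely many $\lambda$. Hence
\[\partial_B\Phi(A)=-\int\tr\big(B\one_{(-\infty,0)}(A-\lambda Y)\big)\,d\mathfrak c(\lambda).\]
We evaluate this with the matrix logarithm, as in the theory of the spectral shift operator \cite{GMN}. If $\im T<0$, the principal logarithm satisfies
\[0\le-\im\log T=\int_0^\infty\im(T+s)^{-1}ds\le\int_\R\im(T+s)^{-1}ds=\pi.\]
So $z\mapsto-\pi^{-1}\im\log(A-zY)$ is bounded and harmonic in the upper half plane. Its boundary value is $\one_{(-\infty,0)}(A-\lambda Y)$ wherever $A-\lambda Y$ is invertible. Poisson's formula at $z=i$ gives
\[\partial_B\Phi(A)=\pi^{-1}\im\tr(B\log T),\qquad T:=A-iY.\]
In particular $\Phi$ is smooth.

For $t\in[0,1]$, let $X_t$ be the solution of
\be\label{eq:sylv}tTX_t+(1-t)X_tT=B.\ee
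It exists and is unique because the spectrum of $T$ lies in the open lower half plane. The derivative of $\log T$ in the direction $B$ equals $\int_0^1X_t\,dt$. For diagonalizable $T$ this is the identity
\[\frac{\log z-\log w}{z-w}=\int_0^1\frac{dt}{tz+(1-t)w},\]
and the general case follows by continuity. Multiply \eqref{eq:sylv} by $X_t^*$ and take the imaginary part of the trace. This gives
\[\im\tr(BX_t)=t\|Y^{1/2}X_t\|_2^2+(1-t)\|X_tY^{1/2}\|_2^2=:\beta(t),\]
and therefore $\pi\,\partial_B^2\Phi(A)=\int_0^1\beta(t)\,dt$.

Now $\|Y^{-1/2}Tf\|^2$ and $\|Y^{-1/2}T^*f\|^2$ are both equal to $\alpha:=\ip f{Yf}+\ip{Af}{Y^{-1}Af}$. By \eqref{eq:sylv},
\begin{align*}
|\ip f{Bf}|&\le t\,|\ip{T^*f}{X_tf}|+(1-t)\,|\ip{X_t^*f}{Tf}|\\
&\le\sqrt\alpha\,\|f\|\big(t\|Y^{1/2}X_t\|_2+(1-t)\|X_tY^{1/2}\|_2\big)\le\sqrt{\alpha\beta(t)}\,\|f\|.
\end{align*}
Squaring and integrating over $t$ yields \eqref{eq:hess}.
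\end{proof}

\subsection{Proof of Theorem \ref{thm:abstract}}
Let $Q_q$ be the projection onto the first $q$ eigenvectors of $A_0$. On its range put
\[A_\omega^q=Q_qA_\omega Q_q,\qquad Y^q=Q_qYQ_q+q^{-2}.\]
Fix $\omega^0\in(0,\omega_+)^\cJ$ and set
\[\Phi_q(\omega)=\int\big[\tr(A^q_\omega-\lambda Y^q)_--\tr(A^q_{\omega^0}-\lambda Y^q)_-\big]\,d\mathfrak c(\lambda).\]
Let $\Phi_\infty$ be the same expression with $A_\omega$ and $Y$ in place of $A_\omega^q$ and $Y^q$. We define
\[\Delta_J=(\pi m)^m\liminf_{q\to\infty}\det\nabla_J^2\Phi_q,\]
where $\nabla_J^2$ is the Hessian in the variables $\omega_J=(\omega_j)_{j\in J}$.

We first prove \eqref{eq:Delta}. By hypothesis I, the form of $A_\omega$ is at least $1$ on $\ker Y$. So $A_\omega^q-\lambda Y^q$ has at most $\rank Y$ negative eigenvalues when $|\lambda|\le q^2$. For such $\lambda$ the integrand of $\Phi_q$ is bounded independently of $q$. For the other $\lambda$, which have Cauchy measure $O(q^{-2})$, it is $O(q)$. For fixed $\lambda$ it converges, by the min-max principle. Hence $\Phi_q\to\Phi_\infty$ pointwise, and by convexity locally uniformly.

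By hypothesis II, $\Phi_\infty$ is $L_j$-Lipschitz in $\omega_j$. Derivatives of convex functions are bounded by difference quotients, so $|\partial_j\Phi_q|\le L_j+o(1)$ uniformly on compact sets. Fix the variables outside $J$ and a compact cube $\mathcal K\subset(0,\omega_+)^J$. For $t>0$ the map $\omega_J\mapsto\nabla_J\Phi_q+t\omega_J$ is injective, and its Jacobian is at least $\det\nabla_J^2\Phi_q$. Changing variables, as in Alexandrov's maximum principle, and letting $t\to0$, we get
\[\int_{\mathcal K}\det\nabla_J^2\Phi_q\,d\omega_J\le\prod_{j\in J}\big(2L_j+o(1)\big).\]
Fatou's lemma, exhaustion by $\mathcal K$ and the bound on the densities give \eqref{eq:Delta}.

To prove \eqref{eq:abstract}, let $A_\omega f=Yg$. Let $f^q$ be the projection of $f$ onto $\Ran Q_q$ in the inner product defined by $A_\omega+\kappa Y$. Then $f^q\to f$, and
\[A_\omega^qf^q=Q_qYg^q,\qquad g^q:=g+\kappa(f-f^q)\to g.\]
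For $x\in\Ran Q_q$ we have $\ip x{Yg^q}^2\le\ip x{Y^qx}\ip{g^q}{Yg^q}$. It follows that
\[\ip{A_\omega^qf^q}{(Y^q)^{-1}A_\omega^qf^q}\le\ip{g^q}{Yg^q}.\]
Put $b^q=(\ip{f^q}{B_jf^q})_{j\in J}$ and $c^q=\|f^q\|^2(\ip{f^q}{Y^qf^q}+\ip{g^q}{Yg^q})$. Proposition \ref{prop:hess}, applied to all linear combinations of the $B_j$, gives the matrix inequality
\[b^q(b^q)^{\mathsf T}\le\pi c^q\,\nabla_J^2\Phi_q.\]
We may assume that $f_1,\dots,f_m$ are nonzero. For large $q$, divide the inequality for $f_a$ by $c_a^q$, sum over $a$, and take determinants:
\[\det[b_1^q,\dots,b_m^q]^2\le(\pi m)^m\,\det\nabla_J^2\Phi_q\;\prod_ac_a^q.\]
Letting $q\to\infty$ gives \eqref{eq:abstract} wherever $\Delta_J<\infty$. \hfill\qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:local}}\label{sec:main}

We write $H$ for the restriction of $H_\omega$ to $\Lambda$, and we work with real functions. In case I we set $E_1=E_0$. Since $H\ge0$, we may assume $I\subset[0,E_1]$ and $\epsilon:=|I|>0$. Let $E$ be the midpoint of $I$, and abbreviate $P=P(I)$, $N=N(I)$. Constants $C,c>0$ may change from line to line and depend on the parameters allowed in the theorems. We use $\rho\ge1/\omega_+$ and $|\cJ|\le C|\Lambda|$ without comment.

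\medskip\paragraph{\it Low modes}
Divide $\Lambda$ into cubes $Q$ of side $h$, where $1/h$ is an integer. Let $e_Q\ge0$ be smooth normalized functions, all rescaled translates of one function, with $e_Q$ supported in the concentric cube of side $h/2$. Let $\Pi$ be the projection onto their span. The Poincar\'e inequality on each $Q$ gives
\be\label{eq:poinc}\|\phi\|^2\le C_0\big(h^2\|\nabla\phi\|^2+\|\Pi\phi\|^2\big),\ee
with $C_0$ independent of $h$. Fix $h$ so that
\be\label{eq:h}(C_0h^2)^{-1}\ge5+E_1+\|\Vp\|_\infty.\ee
Then
\be\label{eq:Pi}H+h^{-2}\Pi\ge E_1+1,\qquad\text{and hence}\qquad P\Pi P\ge h^2P.\ee
In particular $N\le\rank\Pi=h^{-d}|\Lambda|$. Both theorems are therefore trivial for $\epsilon>1$, and we assume $\epsilon\le1$.

For $\psi\in\Ran P$ put $\tilde\psi=\psi-(H-E+h^{-2}\Pi)^{-1}(H-E)\psi$. This is linear in $\psi$, and
\be\label{eq:tilde}\|\tilde\psi-\psi\|\le\epsilon\|\psi\|,\qquad(H-E)\tilde\psi=h^{-2}\Pi(\psi-\tilde\psi).\ee

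\medskip\paragraph{\it Weights}
Applied directly to $H-E$, Theorem \ref{thm:abstract} would give the right power of $\epsilon$ but not of $|\Lambda|$. We therefore apply it with a weight concentrated near a few sites. Let $\gamma\in(0,1/4]$ be the constant of Lemma \ref{lem:detect} below. For a nonempty finite set $S\subset\Z^d$ put
\[\theta(x)=e^{-\gamma\dist(x,S)},\qquad W=\theta(i)^4\ \text{ on }\ i+[0,1)^d,\quad i\in\Z^d.\]
Then $\chi_S\le W\le1$, and
\be\label{eq:theta}\sum_{j\in\cJ}\theta(j)+\int_\Lambda\theta\le C|S|.\ee

\begin{lemma}\label{lem:trace}
For all $\lambda\in\R$, $j\in\cJ$, $S$ and $\omega$,
\[\tr\Big(W^{-1}u_j\,\one_{(-\infty,0)}\big(W^{-1/2}(H-E-\lambda\Pi)W^{-1/2}\big)\Big)\le C\,\theta(j)^{-4}.\]
\end{lemma}

The proof is in Section \ref{sec:proofs}. We write $p_j(\psi)=\ip\psi{u_j\psi}$.

\begin{prop}\label{prop:weighted}
For every $S$ and every $J\subset\cJ$ with $|J|=m$ there is a random variable $\Delta_{S,J}\ge0$ with $\E\Delta_{S,J}\le C\rho^m\prod_{j\in J}\theta(j)^{-4}$ such that, almost surely, for all $\psi_1,\dots,\psi_m\in\Ran P$,
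\[\Big(\det\big[p_j(\tilde\psi_a)\big]_{a\le m,\,j\in J}\Big)^2\le\epsilon^m\Delta_{S,J}\prod_{a=1}^m\|\psi_a\|^2\ip{\tilde\psi_a}{W\tilde\psi_a}.\]
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:abstract} with
\[A_\omega=W^{-1/2}(H-E)W^{-1/2},\quad B_j=W^{-1}u_j,\quad Y=\epsilon W^{-1/2}\Pi W^{-1/2}.\]
Its hypotheses follow from \eqref{eq:Pi} and Lemma \ref{lem:trace}. By \eqref{eq:tilde}, the vectors
\[f=W^{1/2}\tilde\psi,\qquad g=\epsilon^{-1}h^{-2}W^{1/2}(\psi-\tilde\psi)\]
satisfy $A_\omega f=Yg$ and $\ip f{Yf}+\ip g{Yg}\le(4+h^{-4})\epsilon\|\psi\|^2$. Also $\ip f{B_jf}=p_j(\tilde\psi)$. We take $\Delta_{S,J}=(4+h^{-4})^m\Delta_J$.
\end{proof}

\paragraph{\it Independent profiles}
We now need vectors for which the determinants are not small. Define the profile of $\psi$ by
\[r(\psi)=\big(\theta(j)^3p_j(\psi)\big)_{j\in\cJ}\in\R^\cJ.\]
Given $K\ge1$, call $\psi\in\Ran P$ {\it admissible} if $\ip\psi{W\psi}=1$ and $\epsilon\|\psi\|^2\le1/K$.

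The kinetic energy enters through the next lemma, proved in Section \ref{sec:proofs}. In case I it says that $\psi$ has a nonzero local average wherever its profile is nearly maximal.

\begin{lemma}\label{lem:detect}
There are $E_0>0$, $\gamma\in(0,1/4]$ and $\delta\in(0,1/2)$, depending only on $d$, $u$ and $\Vp$, for which the following holds. In each case of Theorem \ref{thm:main} there are $c_0>0$ and an integer $k$, independent of $S$, $I$, $\Lambda$ and $\omega$, with $k=1$ in cases I and III. For every $\omega$ there are linear maps $\ell_j:\Ran P\to\R^k$ such that, if $K$ is large enough in terms of $|S|$, every admissible $\psi$ satisfies
\begin{enumerate}[(a)]
\item $\|r(\psi)\|_\infty\ge c_0/|S|$;
\item $\ell_j(\psi)\neq0$ whenever $r_j(\psi)\ge(1-\delta)\|r(\psi)\|_\infty$.
\end{enumerate}
\end{lemma}

For admissible $\psi$, \eqref{eq:tilde} gives $\|\tilde\psi-\psi\|^2\le1/K$. Each $\sqrt{r_j}$ is a seminorm bounded by $C\|\cdot\|$. In view of (a), we may increase $K$ so that
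\be\label{eq:rclose}\|r(\tilde\psi)-r(\psi)\|_\infty\le\tfrac\delta{10}\|r(\psi)\|_\infty,\qquad\ip{\tilde\psi}{W\tilde\psi}\le4 .\ee
We fix such a $K$ and put $c_1=\delta c_0/(10|S|)$. The next lemma combines the Borsuk--Ulam theorem with the standard coloring of a barycentric subdivision; see \cite{Mat} for both.

\begin{lemma}\label{lem:BU}
Let $\mathcal V\subset\Ran P$ have dimension $kn+1$, and suppose that every element of the sphere $\mathcal S=\{\psi\in\mathcal V:\ip\psi{W\psi}=1\}$ is admissible. Then for every subspace $\mathcal L\subset\R^\cJ$ of dimension $n$ there is $\psi\in\mathcal S$ such that $r(\tilde\psi)$ has Euclidean distance at least $c_1$ from $\mathcal L$.
\end{lemma}

\begin{proof}
Suppose not, and let $y(\psi)$ be the orthogonal projection of $r(\tilde\psi)$ onto $\mathcal L$. By (a) and \eqref{eq:rclose},
\be\label{eq:y}\|y(\psi)-r(\psi)\|_\infty\le\tfrac\delta5\|r(\psi)\|_\infty .\ee
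Thus $y(\psi)\ne0$, which settles the case $n=0$. For $n\ge1$, the map $\hat y=y/\|y\|_\infty$ is even and continuous. It takes values in the polyhedral sphere $\{z\in\mathcal L:\|z\|_\infty=1\}$, which has dimension $n-1$.

This sphere is covered by the open sets $O_j=\{z:|z_j|>1-\delta/5\}$. If $\hat y(\psi)\in O_j$, then \eqref{eq:y} gives $r_j(\psi)\ge(1-\delta)\|r(\psi)\|_\infty$, so $\ell_j(\psi)\ne0$ by (b).

Take the barycentric subdivision of a triangulation so fine that the open star of every vertex $v$ lies in some $O_{j(v)}$. Color each vertex by the dimension of the simplex of which it is the barycenter. There are $n$ colors, and the vertices of any simplex have distinct colors. Let $\beta_v$ be the barycentric coordinates, and define $\Theta:\mathcal S\to(\R^k)^n$ by
\[\Theta_i(\psi)=\sum_{v\text{ of color }i}\beta_v(\hat y(\psi))\,\ell_{j(v)}(\psi).\]
The map $\Theta$ is odd and continuous. For each $\psi$, some $\beta_v(\hat y(\psi))$ is positive. The corresponding term is nonzero, and it is the only nonzero term of its color. So $\Theta$ has no zero. Since $\mathcal S$ is a sphere of dimension $kn$, this contradicts the Borsuk--Ulam theorem.
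\end{proof}

\paragraph{\it The local estimate}
Put $\nu_a=\mu_{k(a-1)+1}(PWP)$. We show that
\be\label{eq:localW}\E\,\nu_1\cdots\nu_m\le C(\rho\epsilon)^m.\ee
Since $\chi_S\le W$, this implies Theorem \ref{thm:local}.

Suppose that $\nu_n\ge K\epsilon$ for some $n\le m$. For $a\le n$, let $\mathcal V_a$ be the span of the first $k(a-1)+1$ eigenvectors of $PWP$. If $\psi\in\mathcal V_a$ and $\ip\psi{W\psi}=1$, then $\|\psi\|^2\le1/\nu_a$, so $\psi$ is admissible. By Lemma \ref{lem:BU} we can choose such vectors $\psi_a\in\mathcal V_a$ successively, with each $r(\tilde\psi_a)$ at distance at least $c_1$ from the span of the preceding ones.

The Gram determinant of $r(\tilde\psi_1),\dots,r(\tilde\psi_n)$ is then at least $c_1^{2n}$. The Cauchy--Binet formula, Proposition \ref{prop:weighted} and \eqref{eq:rclose} give
\[c_1^{2n}\le\frac{(4\epsilon)^n}{\nu_1\cdots\nu_n}\,Z_n,\qquad Z_n:=\sum_{|J|=n}\Delta_{S,J}\prod_{j\in J}\theta(j)^6 .\]
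By \eqref{eq:theta}, $\E Z_n\le C\rho^n\big(\sum_j\theta(j)^2\big)^n\le C\rho^n$. Now take the largest $n\le m$ with $\nu_n\ge K\epsilon$, or $n=0$ if there is none. With $Z_0=1$ we obtain
\[\nu_1\cdots\nu_m\le\sum_{n=0}^m(K\epsilon)^{m-n}(4\epsilon/c_1^2)^nZ_n ,\]
and \eqref{eq:localW} follows.

\medskip\paragraph{\it Counting eigenvalues in cases I and III}
The matrix $[\ip{e_Q}{Pe_{Q'}}]$ has the same nonzero eigenvalues as $P\Pi P$. By \eqref{eq:Pi} there are $N$ of them, each at least $h^2$. The sum of its principal $m\times m$ minors is therefore at least $h^{2m}\binom Nm$.

Consider the minor indexed by $Q_1,\dots,Q_m$. Choose $S$ with $|S|\le m$ so that $\chi_S=1$ on these cubes. The minor is the determinant of a compression of $\chi_SP\chi_S$, so by the min-max principle it is at most $\prod_{a\le m}\mu_a(P\chi_SP)$. Since $k=1$, its expectation is at most $C(\rho\epsilon)^m$. There are at most $(h^{-d}|\Lambda|)^m$ minors, and \eqref{eq:minami} follows.

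\medskip\paragraph{\it Counting eigenvalues in case II}
Put $n=k(m-1)+1$. For $j\in\cJ$, let $W^j$ be the weight belonging to $S=\{j\}$, and set
\[\mu_i(j)=\mu_i(PW^jP),\qquad v_j=\|Pu_jP\|,\qquad v=\sum_jv_j,\qquad t=v/|\cJ|.\]
We have
\be\label{eq:v}u_j\le CW^j,\qquad\sum_j\mu_1(j)\le C_1v,\qquad N\le Cv .\ee
The first bound is clear. The second holds because {\bf (B)} gives $W^j\le C\sum_ie^{-4\gamma\dist(i,j)}u_i$. For the third, \eqref{eq:Pi} gives $h^2N\le\sum_Q\|Pe_Q\|^2\le\sum_Q\|P\one_QP\|$, and we use {\bf (B)} again.

We claim that if $N_0$ is large, then on the event $N\ge N_0$,
\be\label{eq:three}
N^m\le C(\epsilon|\Lambda|)^m+C|\Lambda|^{m-1}\sum_j\mu_1(j)\mu_n(j)^{m-1}+C\epsilon^m\sum_{S\subset\cJ,\,|S|=m}\Delta_{S,S}.
\ee
By \eqref{eq:localW} and Proposition \ref{prop:weighted}, the expectation of the right-hand side is at most $C(\rho\epsilon|\Lambda|)^m$. So the claim finishes the proof.

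Let $\eta>0$ be a small constant, to be fixed below. If $\eta t\le\epsilon$, the first term in \eqref{eq:three} suffices. Give the site $j$ the mass $v_j/v$. If the sites with $\mu_n(j)>\eta t$ have mass at least $1/4$, then the sum in the second term is at least $cv(\eta t)^{m-1}$, and that term suffices. Assume that neither alternative occurs.

The sites with $v_j<t/4$ have mass at most $1/4$. By \eqref{eq:v}, so do the sites with $\mu_1(j)>4C_1v_j$. Hence the set
\[\mathcal G=\{j:\ v_j\ge t/4,\ \ \mu_1(j)\le4C_1v_j,\ \ \mu_n(j)\le\eta t\}\]
has mass at least $1/4$. Keeping $\omega$ fixed, draw $j_1,\dots,j_m$ independently from $\mathcal G$, with probabilities proportional to $v_j$.

Let $P_a\le P$ be the projection onto the span of the first $n$ eigenvectors of the operators $PW^{j_b}P$, $b\ne a$. It does not depend on $j_a$. So the mean of $\tr(P_au_{j_a})/v_{j_a}$ over $j_a$ is at most
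\[\frac4v\sum_j\tr(P_au_j)\le\frac{Cmn}{N}.\]
If $N_0$ is large, then with probability at least $1/2$ we have $\|P_au_{j_a}P_a\|\le v_{j_a}/4$ for all $a$. Call such a draw successful.

For a successful draw, the triangle inequality gives $\|u_{j_a}^{1/2}(P-P_a)\|\ge\sqrt{v_{j_a}}/2$. So there are unit vectors $\psi_a\in\Ran(P-P_a)$ with
\[p_{j_a}(\psi_a)\ge v_{j_a}/4,\qquad\ip{\psi_a}{W^{j_b}\psi_a}\le\eta t\quad(b\ne a).\]
Moreover $\|\tilde\psi_a-\psi_a\|^2\le\epsilon\le\eta t$. Let $W\le\sum_bW^{j_b}$ be the weight belonging to $S=\{j_1,\dots,j_m\}$. For small $\eta$, the definition of $\mathcal G$ and \eqref{eq:v} give
\[p_{j_a}(\tilde\psi_a)\ge v_{j_a}/8,\qquad p_{j_b}(\tilde\psi_a)\le C\eta v_{j_b}\quad(b\ne a),\qquad\ip{\tilde\psi_a}{W\tilde\psi_a}\le Cv_{j_a}.\]
Fix $\eta$ so small that the matrix $[p_{j_b}(\tilde\psi_a)/v_{j_b}]$ is diagonally dominant, with determinant at least $c$. In particular the $j_a$ are distinct. Proposition \ref{prop:weighted} with $J=S$ now yields
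\[v_{j_1}\cdots v_{j_m}\le C\epsilon^m\Delta_{S,S}.\]
The sum of the left-hand side over all successful draws is at least $\frac12(v/4)^m\ge cN^m$. This proves \eqref{eq:three}. \hfill\qed

\section{Proof of Theorem \ref{thm:gauss}}\label{sec:gauss}

Fix a nonzero $u\in C_c^\infty((0,1)^d)$ with $0\le u\le1$. Let $E_0$ be the constant of Theorem \ref{thm:main} for this $u$ and $\Vp=0$. For $T=1,2,4,\dots$, let $a\le1$ be the largest power of $2$ with $a^2(E_1+T+1)\le E_0$. Consider the functions $u_j^a(x)=u(x/a-j)$ that are supported in $\Lambda$.

These functions are orthogonal in $H^s(\R^d)$, with norms at most $Ca^{-s}$. By Bessel's inequality and the hypothesis on the spectral measure, every test function $\phi$ satisfies
\[\sum_j\ip{u_j^a}\phi^2\le Ca^{-2s}\|\phi\|_{H^{-s}}^2\le Ca^{-2s}\,\E\ip V\phi^2 .\]
Take $\tau=ca^s\le1$ with $c$ small. Then the covariance of $V$ minus $\tau^2\sum_ju_j^a\otimes u_j^a$ is positive semidefinite. We may therefore realize $V$ as
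\[V=V'+\tau\sum_j\xi_ju_j^a,\]
where the $\xi_j$ are standard Gaussian variables, independent of each other and of the Gaussian field $V'$.

Condition on $V'$ and on the integer parts $n_j$ of the $\xi_j$. The fractional parts remain independent, with densities bounded by $C(1+|n_j|)$. The potential $V''=V'+\tau\sum_jn_ju_j^a$ is now fixed, and $|V-V''|\le1$.

Suppose that $\sup_\Lambda|V''|\le T+1$. After the dilation $x\mapsto x/a$, the operator $a^2(-\Delta+V+T+1)$ has the form \eqref{eq:H} on the box $\Lambda/a$, with
\[V_1=a^2(V''+T+1)\in[0,2E_0],\qquad\omega_j=a^2\tau(\xi_j-n_j)\in(0,1).\]
The interval $I$ becomes $a^2(I+T+1)\subset(-\infty,E_0]$. By case I of Theorem \ref{thm:main}, the conditional factorial moment is at most
\[CT^C\big(1+\max_j|n_j|\big)^m(|I||\Lambda|)^m.\]

Let $X=\sup_\Lambda|V|$, and let $\Omega_T$ be the event $T/2<X\le T$, or $X\le1$ when $T=1$. On $\Omega_T$ we have $T/2-2\le\sup_\Lambda|V''|\le T+1$. This last event is determined by the conditioning, and it implies $X\ge T/2-3$. By the Cauchy--Schwarz inequality, $\Omega_T$ contributes at most
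\[CT^C\ln^m(2+|\Lambda|)\;\pr(X\ge T/2-3)^{1/2}\,(|I||\Lambda|)^m\]
to the factorial moment. Fernique's theorem on a unit cube and stationarity give $\pr(X\ge x)\le C|\Lambda|e^{-cx^2}$ for $x\ge0$. Summing over $T$ completes the proof. \hfill\qed

\section{Proofs of the auxiliary lemmas}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:trace}]
The trace equals $\sum_a\ip{\Psi_a}{u_j\Psi_a}$, where the functions $W^{1/2}\Psi_a$ are orthonormal and
\be\label{eq:pencil}(H-E-\lambda\Pi)\Psi_a=-\sigma_aW\Psi_a,\qquad\sigma_a>0 .\ee
Choose a $2$-Lipschitz map $x\mapsto x'$, piecewise linear in each coordinate, that sends every cube $Q$ to itself and collapses its concentric cube of side $h/2$ to the center. Put $\zeta(x)=e^{-\dist(x',j)}$. Then $|\nabla\zeta|\le2\zeta$. Both $\zeta$ and $W$ are constant on the support of each $e_Q$, with values $\zeta_Q$ and $W_Q$, so they commute with $\Pi$.

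Let $\Psi$ be one of the $\Psi_a$. Put $\Psi'=\Pi\Psi$, $\Psi''=\Psi-\Psi'$ and $\phi=\zeta\Psi''$. Test \eqref{eq:pencil} against $\zeta^2\Psi''$, which lies in the form domain and in $\ker\Pi$. The term with $\lambda$ vanishes, and the right-hand side is $-\sigma_a\|W^{1/2}\phi\|^2\le0$. Denoting the total potential by $V$, we obtain
\[\|\nabla\phi\|^2-\|\Psi''\nabla\zeta\|^2+\ip\phi{(V-E)\phi}+\ip\phi{\zeta(H-E)\Psi'}\le0 .\]
Since $\Pi\phi=0$, the first three terms add up to at least $\|\phi\|^2$, by \eqref{eq:poinc} and \eqref{eq:h}. The $e_Q$ are smooth and have disjoint supports, so $\|\zeta(H-E)\Psi'\|\le C\|\zeta\Psi'\|$. Thus $\|\phi\|\le C\|\zeta\Psi'\|$, and
\[\ip\Psi{u_j\Psi}\le C\|\zeta\Psi\|^2\le C\|\zeta\Psi'\|^2=C\sum_Q\zeta_Q^2\ip{e_Q}\Psi^2 .\]
Bessel's inequality gives $\sum_a\ip{e_Q}{\Psi_a}^2\le1/W_Q$. Since $\gamma\le1/4$, the trace is at most
\[C\sum_Q\frac{\zeta_Q^2}{W_Q}\le C\theta(j)^{-4}\sum_Qe^{-(2-4\gamma)\dist(Q,j)}\le C\theta(j)^{-4}.\qedhere\]
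\end{proof}

For Lemma \ref{lem:detect} we need some preparation. Let $\varphi>0$ be the periodic solution of $(-\Delta+\Vp)\varphi=0$, normalized by $\int u\varphi^2=1$. It is of class $C^1$. Fix $R$ so that the ball of radius $R$ about the origin contains $[0,1]^d$ and the support of $u$. Let $D_j$ be the ball of radius $R$ about $j$, and let $tD_j$ be the concentric ball of radius $tR$. Suprema and infima below are essential.

\begin{lemma}\label{lem:flat}
Let $D$ be one of the $D_j$, and let $F\in H^1(4D)$ satisfy $F^2\le1$ and $\sup_DF^2\ge1-\eta$. Suppose that
\[\int\nabla F\cdot\nabla(\zeta F)\,\varphi^2\le\eta\int\zeta\varphi^2\qquad\text{for all }0\le\zeta\in C_c^\infty(4D).\]
Then $\int_D(1-F^2+|\nabla F|^2)\le C\eta$, with $C$ depending only on $d$, $R$ and $\varphi$.
\end{lemma}

\begin{proof}
The function $G=1-F^2\ge0$ belongs to $H^1(4D)$, and the hypothesis reads
\be\label{eq:super}\int\nabla\zeta\cdot\nabla G\,\varphi^2\ge2\int\zeta|\nabla F|^2\varphi^2-2\eta\int\zeta\varphi^2 .\ee
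In particular $\operatorname{div}(\varphi^2\nabla G)\le2\eta\varphi^2$. The weak Harnack inequality for nonnegative supersolutions \cite[Theorem 8.18]{GT} gives
\[\int_{2D}G\le C\big(\inf_DG+\eta\big)\le2C\eta .\]
(For $d\le2$ one may add dummy variables.) Now take $\zeta\in C_c^\infty(2D)$ equal to $1$ on $D$. The left-hand side of \eqref{eq:super} equals $-\int G\operatorname{div}(\varphi^2\nabla\zeta)\le C\eta$. This bounds the gradient term.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:detect}]
Let $\psi$ be admissible and put $g=(H-E)\psi\in\Ran P$. Then $\|g\|\le\epsilon\|\psi\|\le K^{-1/2}$. By comparison with the free heat kernel, $e^{-H}$ is bounded from $L^2$ to $L^\infty$, uniformly in $\Lambda$ and $\omega$. Hence $\psi$ is bounded, and
\be\label{eq:g}\|g\|_\infty\le CK^{-1/2}.\ee
Extend $\psi$ and $g$ to $\R^d$, by zero in the Dirichlet case and periodically otherwise. In the periodic case extend $\theta$ periodically as well. Then $p_j(\psi)=\int_{\R^d}u(x-j)\psi^2$. The equation $(H-E)\psi=g$ may be tested against $\zeta\psi$ for any $\zeta\in C_c^\infty(\R^d)$.

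\medskip\noindent{\it Case I.}
Let $\delta$ be small, to be fixed at the end. Put $E_0=\delta$, and choose $\gamma\le1/4$ with $e^{-12\gamma R}\ge1-\delta$. Let
\[F=\psi/\varphi,\qquad M=\sup\theta^3F^2 .\]
By \eqref{eq:theta}, $1=\int_\Lambda W\psi^2\le CM|S|$. For large $K$, \eqref{eq:g} therefore gives $|g|/\varphi\le\delta\sqrt M$. On $4D_j$ we have $F^2\le M_j$, where
\[M_j:=e^{12\gamma R}\theta(j)^{-3}M\ge M.\]
Since $V_1+\sum\omega_ju_j\ge0$, the ground state representation gives, for $0\le\zeta\in C_c^\infty(4D_j)$,
\[\int\nabla F\cdot\nabla(\zeta F)\,\varphi^2\le\int\zeta\big(EF^2+|gF|/\varphi\big)\varphi^2\le2\delta M_j\int\zeta\varphi^2 .\]

Suppose that, for some $\eta\ge0$,
\be\label{eq:nearmax}\theta(j)^3\sup_{D_j}F^2\ge(1-\eta)M .\ee
Then Lemma \ref{lem:flat} applies to $F/\sqrt{M_j}$ with parameter $\eta+2\delta$. It has two consequences, with constants that depend only on $d$, $u$ and $\Vp$. First, since $\int u\varphi^2=1$,
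\be\label{eq:rlarge}r_j(\psi)\ge\big(1-C(\eta+\delta)\big)M .\ee
Second, if $\eta+\delta$ is small enough, the Poincar\'e inequality on $D_j$ forces
\be\label{eq:ell}\ell_j(\psi):=\int_{D_j}\psi/\varphi\neq0 .\ee

The balls $D_j$ cover $\R^d$, so for some $j$ the supremum of $\theta^3F^2$ over $D_j$ equals $M$. This $j$ satisfies \eqref{eq:nearmax} with $\eta=\delta$. By \eqref{eq:rlarge}, $\|r(\psi)\|_\infty\ge(1-2C\delta)M$, which gives (a) for small $\delta$.

Now let $j$ be any site with $r_j(\psi)\ge(1-\delta)\|r(\psi)\|_\infty$. Since $p_j(\psi)\le\sup_{D_j}F^2$, it satisfies \eqref{eq:nearmax} with $\eta=(2C+1)\delta$. We fix $\delta$ so small that \eqref{eq:ell} holds for this $\eta$. This proves (b) with $k=1$.

\medskip\noindent{\it Case II.}
By {\bf (B)} and \eqref{eq:theta},
\[1=\int_\Lambda W\psi^2\le C\sum_j\theta(j)^4p_j(\psi)\le C|S|\,\|r(\psi)\|_\infty,\]
which is (a). Let $r_j(\psi)\ge\|r(\psi)\|_\infty/2$. Then
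\be\label{eq:pj}p_j(\psi)\ge c_0/(2|S|),\ee
and $p_i(\psi)\le Cp_j(\psi)$ whenever $|i-j|\le3R$. By {\bf (B)}, $\int_{2D_j}\psi^2\le Cp_j(\psi)$. For large $K$, \eqref{eq:g} and \eqref{eq:pj} also give $\|g\|_\infty^2\le p_j(\psi)$.

Test the equation against $\zeta^2\psi$, where $\zeta\in C_c^\infty(2D_j)$ equals $1$ on $D_j$. We find
\[\int_{D_j}|\nabla\psi|^2\le Cp_j(\psi)\le C_2\int_{D_j}\psi^2,\]
with $C_2$ independent of $S$. Let $k$ be the number of Neumann eigenvalues of $D_j$ that do not exceed $C_2$. Let $\ell_j(\psi)\in\R^k$ list the coefficients of $\psi|_{D_j}$ along the corresponding eigenfunctions. Since $\psi|_{D_j}\neq0$, the last inequality shows that $\ell_j(\psi)\ne0$.

\medskip\noindent{\it Case III.}
Assertion (a) and the bound \eqref{eq:pj} hold as in case II. Fix $x_j\in D_j\cap\Lambda$, and define $T_j:\Ran P\to\R^2$ by $T_j\psi=(\psi(x_j),\psi'(x_j))$. The Wronskian of $\psi_1,\psi_2\in\Ran P$ vanishes at the left endpoint of $\Lambda$. Its derivative is $\psi_2(H-E)\psi_1-\psi_1(H-E)\psi_2$. Hence
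\[|\det(T_j\psi_1,T_j\psi_2)|\le2\epsilon\|\psi_1\|\|\psi_2\|,\]
and the second singular value of $T_j$ is at most $\sqrt{2\epsilon}$.

Let $\ell_j(\psi)$ be the component of $\psi$ along a top eigenvector of $T_j^*T_j$. If $\ell_j(\psi)=0$, then $|T_j\psi|^2\le2\epsilon\|\psi\|^2\le2/K$. Gronwall's inequality on $D_j\cap\Lambda$ then gives
\[p_j(\psi)\le C\big(|T_j\psi|^2+\|g\|^2\big)\le3C/K.\]
For large $K$ this contradicts \eqref{eq:pj}. So (b) holds with $k=1$.
\end{proof}

\begin{thebibliography}{CGK2}

\bibitem[AW]{AW} M. Aizenman and S. Warzel, On the joint distribution of energy levels of random Schr\"odinger operators, J. Phys. A 42 (2009), 045201.

\bibitem[BHS]{BHS} J. Bellissard, P. D. Hislop and G. Stolz, Correlation estimates in the Anderson model, J. Stat. Phys. 129 (2007), 649--662.

\bibitem[CGK1]{CGK} J.-M. Combes, F. Germinet and A. Klein, Generalized eigenvalue-counting estimates for the Anderson model, J. Stat. Phys. 135 (2009), 201--216.

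\bibitem[CGK2]{CGK2} J.-M. Combes, F. Germinet and A. Klein, Poisson statistics for eigenvalues of continuum random Schr\"odinger operators, Anal. PDE 3 (2010), 49--80.

\bibitem[CHK]{CHK} J.-M. Combes, P. D. Hislop and F. Klopp, An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schr\"odinger operators, Duke Math. J. 140 (2007), 469--498.

\bibitem[DE]{DE} A. Dietlein and A. Elgart, Level spacing and Poisson statistics for continuum random Schr\"odinger operators, J. Eur. Math. Soc. 23 (2021), 1257--1293.

\bibitem[ES]{ES} A. Elgart and D. Schmidt, Eigenvalue counting inequalities, with applications to Schr\"odinger operators, J. Spectr. Theory 5 (2015), 251--278.

\bibitem[GMN]{GMN} F. Gesztesy, K. A. Makarov and S. N. Naboko, The spectral shift operator, Oper. Theory Adv. Appl. 108 (1999), 59--90.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, {\it Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

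\bibitem[GV]{GV} G. M. Graf and A. Vaghi, A remark on the estimate of a determinant by Minami, Lett. Math. Phys. 79 (2007), 17--22.

\bibitem[HK]{HK} P. D. Hislop and M. Krishna, Eigenvalue statistics for random Schr\"odinger operators with non rank one perturbations, Comm. Math. Phys. 340 (2015), 125--143.

\bibitem[KLM]{KLM} A. Klein, O. Lenoble and P. M\"uller, On Mott's formula for the ac-conductivity in the Anderson model, Ann. of Math. 166 (2007), 549--577.

\bibitem[K]{K} F. Klopp, Inverse tunneling estimates and applications to the study of spectral statistics of random operators on the real line, J. Reine Angew. Math. 690 (2014), 79--113.

\bibitem[Ma]{Mat} J. Matou\v sek, {\it Using the Borsuk--Ulam theorem}, Springer, 2003.

\bibitem[Mi]{Min} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, Comm. Math. Phys. 177 (1996), 709--725.

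\bibitem[TV]{TV} M. Tautenhahn and I. Veseli\'c, Minami's estimate: beyond rank one perturbation and monotonicity, Ann. Henri Poincar\'e 15 (2014), 737--754.

\end{thebibliography}

\end{document}
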